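\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CMT}{{\bf C_{MT}}}
\renewcommand{\d}{\,\mathrm{d}}
\numberwithin{equation}{section}

\begin{document}
\title{Long averages of Montgomery's function\\ without the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the average of Montgomery's function $F(\alpha,T)$ over a long interval lies between $0.9288$ and $1.54$. The expected value is $1$, and Carneiro, Milinovich, and Ramos obtained the bounds $0.9303$ and $1.3208$ under the Riemann hypothesis. We also prove the conjectured lower bound $1-\varepsilon$ for all lengths outside a set of bounded logarithmic measure. The main difficulty is that zeros off the critical line can have nearly equal ordinates while being far from each other. We overcome it by combining a Hilbert space inequality with a zero-density estimate and a fourth moment.
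\end{abstract}

\maketitle

\section{Introduction}

\subsection{Montgomery's function}
Let $\rho=\beta+i\gamma$ run over the non-trivial zeros of $\zeta(s)$, with multiplicity, and let $N(T)$ count those with $0<\gamma\le T$. No unproved hypothesis is made in this paper. For $\alpha\in\R$ and $T\ge15$, Montgomery's function \cite{M} is
\[
F(\alpha,T):=\frac1{N(T)}\sum_{0<\gamma,\gamma'\le T}T^{i\alpha(\gamma-\gamma')}\,w(\gamma-\gamma'),\qquad w(u):=\frac4{4+u^2}.
\]
It involves only the ordinates, so it makes sense whether or not the Riemann hypothesis (RH) holds. It is even, and it is non-negative because $w$ has a positive Fourier transform. Goldston \cite{G} showed under RH that the pair correlation conjecture amounts to
\begin{equation}\label{conj}
\lim_{T\to\infty}\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha=1\qquad(b\ge1,\ \ell>0).
\end{equation}

\subsection{The average value of $F(\alpha,T)$}
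Under RH and for large $\ell$, the average in \eqref{conj} was placed between $1/3$ and $2$ by Goldston \cite{G2} and Goldston and Gonek \cite{GG}. Carneiro, Chandee, Chirre, and Milinovich \cite{CCChiM} obtained $0.9278$ and $1.3302$, and Carneiro, Milinovich, and Ramos \cite[Theorem 1 and Corollary 2]{CMR} obtained $0.9303$ and $1.3208$. Without RH much less seems to be known. Fujii's moment estimates \cite{Fu} give the upper bound $O(1)$, and with these a general result of Das, Ismoilov, and Ramos \cite[Theorem 2 and the remark after it]{DIR} gives the lower bound $1/2$.

Our main result removes RH from the theorem of \cite{CMR}, at some cost in the constants. Put
\[
c_0:=\min_{x\in\R}\frac{\sin x}{x}=-0.217233\ldots,\qquad
\CMT:=\frac12+\frac1{\sqrt2}\cot\frac1{\sqrt2}=1.327499\ldots,
\]
the second being the constant of Montgomery and Taylor \cite{M2}.

\begin{theorem}\label{main}
Let $b\ge1$ and $\varepsilon>0$. Unconditionally, as $T\to\infty$,
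\[
1+c_0(\CMT-1)-\varepsilon+o(1)<\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha<1.537+\varepsilon+o(1).
\]
The upper bound holds for $\ell\ge\ell_0(\varepsilon)$, uniformly in $b$. The lower bound holds for $\ell\ge\ell_0(b,\varepsilon)$.
\end{theorem}

\begin{corollary}
Let $b\ge1$ and $\ell\ge\ell_0(b)$. For all sufficiently large $T$,
\[
0.9288<\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha<1.54.
\]
\end{corollary}

The unconditional lower bound thus exceeds the conditional one in \cite{CCChiM} and is within $0.0015$ of the one in \cite{CMR}. The proof (see Proposition \ref{square}) also gives
\[
H(T):=\frac1{N(T)}\,\#\{(\rho,\rho'):0<\gamma=\gamma'\le T\}\le1.537+o(1).
\]
A bound of this form with a constant below $2$ was considered as a hypothesis by Goldston and Suriajaya \cite{GS}. Note that $H(T)$ counts distinct zeros on a common horizontal line as well as multiple zeros, so bounds for multiplicities do not control it.

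\subsection{The conjectured lower bound for most lengths}
If a small set of lengths is omitted, the lower bound can be raised to its expected value.

\begin{theorem}\label{most}
There is an absolute constant $C$ such that, for all $T\ge15$ and $b\ge1$,
\[
\int_b^\infty\Big(H(T)-\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha\Big)_+\frac{\d\ell}{\ell}\le C.
\]
In particular, since $H(T)\ge1$, the average is at least $1-\varepsilon$ for every $\ell\ge b$ outside a set of measure at most $C/\varepsilon$ with respect to $\mathrm{d}\ell/\ell$.
\end{theorem}

\noindent{\sc Remark.} If \eqref{conj} is true, the constant $1$ here is optimal. The exceptional set may depend on $T$, and we cannot remove it: our methods do not exclude a positive proportion of pairs of zeros about $0.7/\ell$ mean spacings apart. If RH is assumed and one asks for every large $\ell$, the constants of \cite{CMR} remain better than those of Theorem \ref{main}.

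\subsection{The method and its sources}
The argument of \cite{CMR} needs a test function to be non-negative at all differences of zeros, and this fails off the critical line. Alp\"oge and Furman \cite{AF} found a substitute, based on the inertia of a Hermitian form, in their proof that more than two thirds of the zeros are simple and critical. Lemma \ref{hilbert} is a weighted, approximate version of their inequality, in the formulation of Lamzouri \cite{La}; compare also the clipping in \cite{K}. The use of $c_0$ comes from \cite{G2,CCChiM}.

For the lower bound we exploit the fact that zeros off the line come in pairs with exactly equal ordinates, which raises the average. For the upper bound such zeros work against us. A group of $m$ zeros with nearly equal ordinates contributes about $m^2$, while the inertia argument detects only a linear function of $m$. Lemmas \ref{line} and \ref{tail} close this gap. The latter uses a hyperbolic secant to gain positivity in a strip, a device of Tsang \cite{Ts2} that was applied to pair correlation in \cite{BGSTB}.

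\subsection{Notation}
We write $e(u)=e^{2\pi iu}$, $\widehat f(\alpha)=\int f(x)e(-\alpha x)\d x$, $\sinc u=(\sin u)/u$ and $u_+=\max\{u,0\}$. The characteristic function and the measure of a set $E$ are $\chi_E$ and $|E|$. We put $L=\log T$ and $N=N(T)\sim TL/2\pi$. To each zero with $0<\gamma\le T$ we attach the point
\[
z=x+iy,\qquad x=\frac{\gamma L}{2\pi},\quad y=\frac{(\beta-\frac12)L}{2\pi}.
\]
These points form a multiset $\ZZ$ that is invariant under conjugation. Sums over $z,z'$ run over $\ZZ$ unless stated otherwise.

\section{The framework}

\subsection{Number theoretic input}
We use the following unconditional results.

\smallskip\noindent
(I) (Fujii \cite{Fu}; see also \cite[Theorem 4]{Ts1}.) If $h\asymp1/L$, then $\int_0^T(N(t+h)-N(t))^4\d t\ll T$. Hence, if $\nu_k$ counts the points with $k\le x<k+1$,
\begin{equation}\label{fujii}
\sum_k\nu_k^4\ll N,\qquad\text{and so}\qquad\sum_{z,z'}(1+|x-x'|)^{-2}\ll N.
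\end{equation}

\smallskip\noindent
(II) (\cite[Theorem 1]{BGSTB}.) Uniformly for $|\alpha|\le1$,
\[
\frac1N\sum_{0<\gamma,\gamma'\le T}\frac{4\,T^{\alpha(\rho-\rho')}}{4-(\rho-\rho')^2}=(1+o(1))\,T^{-2|\alpha|}L+|\alpha|+o(1).
\]

\smallskip\noindent
(III) (Hughes and Rudnick \cite[Theorem 1.1]{HR}.) Let $K$ be real and even with $\widehat K\in C_c^\infty(-\frac12,\frac12)$. Let $\omega\ge0$ be a Schwartz function with $\int\omega=1$ and $\widehat\omega$ compactly supported. With respect to the measure $\omega(\tau/T-1)\d\tau/T$, the first four moments of
\[
\sum_{\text{all }\rho}K\Big(\frac L{2\pi}\Big(\frac{\rho-1/2}{i}-\tau\Big)\Big)
\]
tend to those of a Gaussian with mean $\int K$ and variance $\int|\alpha|\widehat K(\alpha)^2\d\alpha$.

\smallskip\noindent
(IV) (Conrey \cite{Co}, Theorem 2 and the Proposition behind it, which allows shifts of either sign.) Fix $0<\theta<4/7$, $a>0$ and a real polynomial $P$ with $P(0)=0$, $P(1)=1$. Put $M(s)=\sum_{n\le T^\theta}\mu(n)n^{a/L-s}P\big(1-\frac{\log n}{\theta L}\big)$. Then
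\[
\lim_{T\to\infty}\frac1T\int_1^T\big|\zeta M(\tfrac12+\tfrac aL+it)\big|^2\d t=1+\frac{1-e^{-2a}}{2a\theta}\int_0^1\big(P'(u)-a\theta P(u)\big)^2\d u.
\]

\smallskip\noindent
(V) (Jutila \cite{J}.) Uniformly for $\sigma\ge\frac12$, the number of zeros with $\beta>\sigma$ and $0<\gamma\le T$ is $\ll_\varepsilon T^{1-(1-\varepsilon)(\sigma-1/2)}L$.

\smallskip
From the last two we get, by Selberg's method, a density estimate with explicit constants.

\begin{lemma}\label{density}
For fixed $Y\ge0.48$,
\begin{align}
\frac1N\sum_z(y-Y)_+&\le\frac1{12}\,e^{-16\pi Y/7}+o(1),\label{d1}\\
\frac1N\sum_{z:\,y>Y}(\cosh\pi y-\cosh\pi Y)&\le\frac{2\pi}{27}\,e^{-9\pi Y/7}+o(1).\label{d2}
\end{align}
\end{lemma}

\begin{proof}
Take $a=2\pi Y$ and let $J$ be the limit in (IV). Littlewood's lemma and the concavity of the logarithm give
\[
2\pi\sum_{0<\gamma\le T}(\beta-\tfrac12-\tfrac aL)_+\le\tfrac12T\log J+o(T).
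\]
So the left side of \eqref{d1} is at most $(J-1)/4\pi+o(1)$. For $P(u)=\sinh(a\theta u)/\sinh(a\theta)$, which is a limit of admissible polynomials in $C^1[0,1]$, one has $J-1=(1-e^{-2a})/(e^{2a\theta}-1)$. Letting $\theta\to4/7$ gives the bound $1/(4\pi(e^{16\pi Y/7}-1))$. This implies \eqref{d1}, because $1-e^{-16\pi Y/7}>3/\pi$.

For $y>Y$ we have
\[
2(\cosh\pi y-\cosh\pi Y)\le e^{\pi y}-e^{\pi Y}=\pi e^{\pi Y}(y-Y)+\pi^2\int_Y^\infty e^{\pi t}(y-t)_+\d t.
\]
By (V), $\sum_z(y-t)_+\ll Ne^{-5t}$ uniformly for $t\ge0$. We may therefore apply \eqref{d1} under the integral sign, and \eqref{d2} follows.
\end{proof}

\subsection{Reduction to clusters}
Given $0<\delta\le1$ and $\vartheta\in[0,1)$, cut $\R$ into the cells $[(j+\vartheta)\delta,(j+1+\vartheta)\delta)$. The points of $\ZZ$ whose real parts lie in the $j$-th cell form the \emph{cluster} $\CC_j$, of size $m_j$. Clusters are invariant under conjugation, and \eqref{fujii} gives
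\begin{equation}\label{m4}
\sum_jm_j^4\ll N
\end{equation}
with an absolute constant. All our estimates for cluster sizes will be uniform in $\vartheta$. Put $P_j(\alpha)=\sum_{z\in\CC_j}e(\alpha x)$.

\begin{lemma}\label{reduce}
Let $\varepsilon>0$, $\ell\ge\ell_0(\varepsilon)$ and $\delta=\ell^{-1/2}$. For each large $T$ there is a $\vartheta$ such that, for all real $b$,
\[
\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha=\frac1N\sum_j\frac1\ell\int_b^{b+\ell}|P_j(\alpha)|^2\d\alpha+O(\varepsilon).
\]
\end{lemma}

\begin{proof}
Choose $\phi_\pm\in C_c^\infty(\R)$ with $\phi_-\le\chi_{[0,1]}\le\phi_+$ and $\int(\phi_+-\phi_-)\le\varepsilon$. Since $F\ge0$, the left side lies between the two numbers
\[
\frac1\ell\int_\R\phi_\pm\Big(\frac{\alpha-b}\ell\Big)F(\alpha,T)\d\alpha=\frac1N\sum_{z,z'}e(b(x-x'))\,\widehat{\phi_\pm}(\ell(x'-x))\,w(\gamma-\gamma').
\]
For pairs in the same cluster, $w=1+O(L^{-2})$. By \eqref{m4} and the bound $|P_j|\le m_j$, these pairs give the stated main term with an error $O(\varepsilon)$.

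If $\vartheta$ is chosen uniformly at random, two points with $|x-x'|=d$ lie in different clusters with probability at most $d/\delta$. Moreover,
\[
\frac d\delta\,\big(|\widehat{\phi_+}(\ell d)|+|\widehat{\phi_-}(\ell d)|\big)\ll_\varepsilon\ell^{-1/2}(1+d)^{-2}.
\]
By \eqref{fujii}, there is a $\vartheta$ for which the remaining pairs contribute $O_\varepsilon(\ell^{-1/2})$, for both signs and all $b$.
\end{proof}

\subsection{A Hilbert space inequality}
Let $\eta\in C_c^\infty(-\frac12,\frac12)$ be real and even with $\int\eta^2=1$, and set
\[
C(\eta):=\int\eta(u)^4\d u+\iint|u-v|\,\eta(u)^2\eta(v)^2\d u\d v.
\]
This tends to $4/3$ as $\eta^2$ tends in $L^2$ to $\chi_{[-1/2,1/2]}$. It tends to $\CMT$ as $\eta^2$ tends to the normalized multiple of $\cos(\sqrt2u)\chi_{[-1/2,1/2]}(u)$; see \cite{M2}. In $L^2(\R)$ define
\[
A_z(u)=\eta(u)e(xu)\cosh(2\pi yu),\qquad B_z(u)=\eta(u)e(xu)\sinh(2\pi yu).
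\]
Then $A_{\bar z}=A_z$ and $\|A_z\|^2-\|B_z\|^2=1$.

\begin{lemma}\label{hilbert}
Fix $\eta$ and let $c>0$. Split $\ZZ$ into parts $\ZZ_k$. To each part assign a finite-dimensional subspace $U_k\subset L^2(\R)$ and a level $\lambda_k\in(0,c]$, with $\lambda_k=c$ whenever $\ZZ_k$ contains a non-real point. Then
\[
\sum_k\Big(2\lambda_k\sum_{z\in\ZZ_k}\big(1-\dist(A_z,U_k)^2\big)-\lambda_k^2\dim U_k\Big)\le(C(\eta)+o(1))N,
\]
where the $o(1)$ depends only on $\eta$ and $T$.
\end{lemma}

\begin{proof}
Let $G$ be the operator with kernel $\eta(u)\eta(v)\sum_ze(z(u-v))$. Grouping $z$ with $\bar z$ shows that $G=\sum_z(A_zA_z^*-B_zB_z^*)$. With $h=\eta^2*\eta^2$ we have
\[
\tr G^2=\int h(\alpha)\Big|\sum_ze(\alpha z)\Big|^2\d\alpha=\sum_{0<\gamma,\gamma'\le T}\int h(\alpha)\,T^{\alpha(\rho-\rho')}\d\alpha.
\]
Integrate (II) against $h-h''/(4L^2)$. Two integrations by parts cancel the weight, and we get
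\[
\tr G^2=\Big(h(0)+\int|\alpha|h(\alpha)\d\alpha+o(1)\Big)N=(C(\eta)+o(1))N.
\]

Order the parts so that $\lambda_1\ge\lambda_2\ge\cdots$. Let $\Pi_k$ project onto the orthogonal complement of $U_1+\dots+U_{k-1}$ in $U_1+\dots+U_k$, and put $X=\sum\lambda_k\Pi_k$. Then $\tr X^2\le\sum\lambda_k^2\dim U_k$ and $0\le X\le c$. Also, $X$ is at least $\lambda_k$ times the projection onto $U_k$. For $z\in\ZZ_k$ we have $B_z=0$ or $\lambda_k=c$, so
\[
\langle XA_z,A_z\rangle-\langle XB_z,B_z\rangle\ge\lambda_k\big(\|A_z\|^2-\dist(A_z,U_k)^2\big)-c\|B_z\|^2=\lambda_k\big(1-\dist(A_z,U_k)^2\big).
\]
Sum over $z$ and use $2\tr GX-\tr X^2\le\tr G^2$.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{main}}

Since $|P_j|\le m_j$, Lemma \ref{reduce} reduces the upper bound to the following statement.

\begin{proposition}\label{square}
If $\delta$ is sufficiently small and $T$ is sufficiently large, then $\sum_jm_j^2\le1.537\,N$.
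\end{proposition}

\subsection{Zeros with a common ordinate}
The first lemma says that the vectors $A_z$ in one cluster are close to a single line, provided $|y|$ is not too large.

\begin{lemma}\label{line}
Let $0\le y\le Y\le0.9$. In $L^2[-\frac12,\frac12]$, the squared distance from $\cosh(2\pi yu)$ to the line spanned by $\cosh(2\pi Yu)$ is at most $\frac1{12}+\frac{13}{12}(Y-0.48)_+$.
\end{lemma}

\begin{proof}
We may assume $Y>0$. Let $S(y)=\sinh(\pi y)/(\pi y)$; its product formula gives $S(y)\le e^{\pi^2y^2/6}$. The function $\cosh(2\pi yu)$ has mean $S(y)$, and its $n$-th Fourier coefficient for $n\ne0$ is $(-1)^nS(y)\,y^2/(y^2+n^2)$. With $t=y^2/Y^2$,
\[
0\le\frac{Y^2}{Y^2+n^2}-\frac{y^2}{y^2+n^2}\le(1-t)\frac{Y^2}{Y^2+n^2}.
\]
Subtract $\cosh(2\pi Yu)\,S(y)/S(Y)$ and apply Parseval's identity. With $a=\pi^2Y^2/6$, the squared distance is at most $(1-t)^2e^{2at}q(\pi Y)$, where
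\[
q(\pi Y)=\sum_{n\ne0}\frac{Y^4}{(Y^2+n^2)^2},\qquad\text{that is,}\qquad q(v)=\frac v2\coth v+\frac{v^2}{2\sinh^2v}-1.
\]
The function $q$ is increasing. It is also convex, since $2q''(v)=v\,(2v(2+\cosh2v)-3\sinh2v)/\sinh^4v$ and the numerator has non-negative Taylor coefficients.

The maximum $\Gamma(Y)$ of $(1-t)^2e^{2at}$ over $0\le t\le1$ equals $1$ if $a\le1$ and $e^{2(a-1)}/a^2$ otherwise. It is non-decreasing and convex in $Y$, and hence so is $\Gamma(Y)q(\pi Y)$. It therefore suffices to check the claim at $Y=0.48$ and $Y=0.9$. There $\Gamma(Y)q(\pi Y)$ is less than $0.08$ and $0.53$ respectively, while the claimed bounds are $0.083\ldots$ and $0.538\ldots$.
\end{proof}

\subsection{Large clusters}
For $s>0$ define
\[
\kappa(s)=\int_0^1(1-v)\sech(sv)\sinc\Big(\frac{\pi v}2\Big)\d v,\qquad V(s)=\frac12\int_0^1v(1-v)^2\sech^2(sv)\d v.
\]

\begin{lemma}\label{tail}
Fix an integer $n$ and a number $s\ge2$ with $n\kappa(s)>1$. Then
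\begin{equation}\label{tailbound}
\frac1N\sum_j(m_j-n)_+\le\frac1{\kappa(s)}\left(\frac{27\,V(s)^2}{128\,(n\kappa(s)-1)^3}+\frac{e^{-9s/7}}{10s}\right)+\delta+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(s)$, $V=V(s)$ and $Y=s/\pi$.

\smallskip\noindent{\it Step 1: The kernel.}
Let $K=K_0*K_1$, where
\[
K_0(x)=\frac12\sinc^2\Big(\frac{\pi x}2\Big),\qquad K_1(x)=\frac1{2Y}\sech\frac{\pi x}{2Y},\qquad\widehat K(\alpha)=\frac{(1-2|\alpha|)_+}{\cosh(2\pi Y\alpha)}.
\]
Then $\int K=1$, $\int_{-1/2}^{1/2}K=\kappa$ and $\int|\alpha|\widehat K^2=V$. Adding up the variation of $K_0$ over its lobes gives $\|K_0'\|_1\le1+2\sum_{k\ge1}(\pi k)^{-2}=\frac43$. Hence $\|K''\|_1\le\|K_0'\|_1\|K_1'\|_1\le4/(3Y)$.

To meet the hypotheses of (III), replace $K_0$ by the multiple of $K_0((1-\epsilon)x)\varphi(\epsilon x)$ that has integral $1$, where $\varphi,\widehat\varphi\ge0$, $\varphi(0)=1$ and $\widehat\varphi\in C_c^\infty(-\frac14,\frac14)$. This preserves $K_0,\widehat{K_0}\ge0$. As $\epsilon\to0$ it changes $\kappa$, $V$ and $\|K_0'\|_1$ by amounts tending to $0$. We let $\epsilon\to0$ after $T\to\infty$ and suppress these changes.

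\smallskip\noindent{\it Step 2: A lower bound at each zero.}
Call a cluster \emph{large} if $m_j>n$ and all its ordinates lie in $[2\sqrt T,T-2\sqrt T]$. The second condition discards only $o(N)$ points. Let $R$ be the number of large clusters. Let $E$ be the union of the intervals of length $1+\delta$ concentric with their cells, so that $|E|\le(1+\delta)R$. We may assume $R>0$. Put
\[
\Phi(z)=\int_EK(z-t)\d t,\qquad D(t)=\sum_zK(z-t).
\]
The function $D$ is real on $\R$, and $\sum_z\operatorname{Re}\Phi(z)=\int_ED$.

The function $K^y(x):=\operatorname{Re}K(x+iy)$ has Fourier transform $\widehat K(\alpha)\cosh(2\pi y\alpha)$. For $|y|\le Y$, the quotient $\cosh(2\pi y\alpha)/\cosh(2\pi Y\alpha)$ is the Fourier transform of a probability measure, so $K^y\ge0$. Also
\[
\int_{-1/2}^{1/2}K^y=\int\widehat K(\alpha)\cosh(2\pi y\alpha)\sinc(\pi\alpha)\d\alpha\ge\kappa.
\]
Thus for $|y|\le Y$ we have $\operatorname{Re}\Phi(x+iy)\ge0$ for all $x$, and $\operatorname{Re}\Phi(x+iy)\ge\kappa$ when $x$ lies in the cell of a large cluster.

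The function $\Phi$ has exponential type at most $\pi$. Since $\int K''=0$, we have $|\Phi''|\le\frac12\|K''\|_1\le2/(3Y)$ on $\R$. Bernstein's inequality then gives $|\Phi^{(2k)}|\le2\pi^{2k-2}/(3Y)$ on $\R$ for $k\ge1$. Expanding about $x$, we find for $|y|>Y$ that
\[
|\operatorname{Re}\Phi(x+iy)-\operatorname{Re}\Phi(x+iY)|\le\frac2{3\pi^2Y}(\cosh\pi y-\cosh\pi Y).
\]
By \eqref{d2}, these errors, for both signs of $y$, add up to at most $(\frac8{81s}e^{-9s/7}+o(1))N$. Since $nR\le N$, we have $nR\ge n|E|-\delta N$, and therefore
\begin{equation}\label{step2}
\kappa\sum_j(m_j-n)_+\le\int_E(D-n\kappa)+\Big(\frac{e^{-9s/7}}{10s}+\kappa\delta+o(1)\Big)N.
\end{equation}

\smallskip\noindent{\it Step 3: The fourth moment.}
Regard the sum in (III) as a function of $t=\tau L/2\pi$, and write it as $1+\sqrt V\,Z(t)$. On $E$ it equals $D(t)+O(1/T)$. Indeed, the zeros omitted from $D$ have $|\gamma-\tau|\ge\sqrt T$, and $K(x+iy)\ll_A e^{\pi|y|}(1+|x|)^{-A}$.

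Choose $\omega$ in (III) with $(1+\epsilon)\omega\ge1$ on $[-1,0]$. For the resulting probability measure, the Gram matrix of $1$, $Z$, $(Z^2-1)/\sqrt2$ tends to the identity. Apply Bessel's inequality to the function $\chi_E(t)/((1+\epsilon)\omega(\tau/T-1))$. It takes values in $[0,1]$ and has mean $p=2\pi|E|/((1+\epsilon)TL)$. If $\mu_1$ and $\mu_2$ are the Lebesgue averages of $Z$ and $Z^2$ over $E$, we obtain
\[
p^2\Big(1+\mu_1^2+\tfrac12(\mu_2-1)^2\Big)\le(1+o(1))\,p.
\]
The bracket is at least $\mu_1^4/2$: this is clear if $|\mu_1|\le1$, and otherwise it follows from $\mu_2\ge\mu_1^2$. As $\epsilon$ is arbitrary, $|E|\mu_1^4\le(2+o(1))N$. Finally, $u-v\le27u^4/(256v^3)$ for real $u$ and $v>0$, so
\[
\int_E(D-n\kappa)=|E|\big(\sqrt V\mu_1-(n\kappa-1)\big)+o(N)\le\Big(\frac{27V^2}{128(n\kappa-1)^3}+o(1)\Big)N.
\]
Together with \eqref{step2}, this proves the lemma.
\end{proof}

In Section \ref{numerics} we choose $s$ in terms of $n$ and deduce that $\sum_j(m_j-n)_+\le(\tau_n+\delta+o(1))N$, where
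\begin{equation}\label{taus}
\tau_4=0.009,\qquad\tau_5=0.0024,\qquad\tau_6=0.001,\qquad\sum_{n\ge7}\tau_n\le0.0037.
\end{equation}

\subsection{Proof of Proposition \ref{square}}
Let $\varepsilon>0$ be small and let $\delta\le\varepsilon^2$. Choose $\eta$ with $\eta^2\le1+\varepsilon$ and $C(\eta)\le\frac43+\varepsilon$.

\smallskip\noindent{\it Step 1: Choice of the subspaces.}
We apply Lemma \ref{hilbert} with $c=8/3$, taking the non-empty clusters as parts. A cluster of size $1$ is a real point $z$. We give it the level $1$ and the line spanned by $A_z$, and it contributes $1$.

A cluster with $m_j\ge2$ receives the level $8/3$. Let $d_j$ be the number of its points with $y>0.9$. Among its points with $0\le y\le0.9$, let $z_j$ have the largest imaginary part, $Y_j$ say. If there is no such point, omit $z_j$ and put $Y_j=0$. Let $U_j$ be spanned by $A_{z_j}$ and by the $A_z$ with $z\in\CC_j$ and $y>0.9$. Then $\dim U_j\le1+d_j$.

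For $|y|\le0.9$, moving $x$ within its cell changes $A_z$ by $O(\delta)$ in norm. If $Y_j=0$, all the distances $\dist(A_z,U_j)$ are therefore $O(\delta)$. If $Y_j>0$, the distance vanishes at the two points $z_j$ and $\bar z_j$. In both cases Lemma \ref{line} gives
\[
\sum_{z\in\CC_j}\dist(A_z,U_j)^2\le(m_j-2)\Big(\frac1{12}+\frac{13}{12}(Y_j-0.48)_+\Big)+O(\varepsilon m_j).
\]
Insert this in Lemma \ref{hilbert}, subtract $N=\sum m_j$, and multiply by $9/7$. The result is
\[
\sum_{m_j\ge2}(5m_j-8)\le\Big(\frac37+O(\varepsilon)\Big)N+W,\qquad W:=\sum_{m_j\ge2}\Big(\frac{52}7(m_j-2)(Y_j-0.48)_++\frac{64}7d_j\Big).
\]
Since $m^2-m=5m-8+(m-2)(m-4)$, it follows that
\begin{equation}\label{key}
\sum_jm_j^2\le\Big(\frac{10}7+O(\varepsilon)\Big)N+W+\sum_{m_j\ge5}(m_j-2)(m_j-4).
\end{equation}

\smallskip\noindent{\it Step 2: The last sum.}
For $m\ge5$ we have $(m-2)(m-4)=3(m-4)+2\sum_{n\ge5}(m-n)_+$. By \eqref{m4}, clusters with $m_j>1/\varepsilon$ contribute $O(\varepsilon N)$. For the others only the terms with $n\le1/\varepsilon$ occur. By \eqref{taus}, the last sum in \eqref{key} is therefore at most
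\[
\Big(3\tau_4+2\sum_{n\ge5}\tau_n+O(\varepsilon)\Big)N\le(0.0412+O(\varepsilon))N.
\]

\smallskip\noindent{\it Step 3: The term $W$.}
Let $\Psi(y)=2(y-0.48)_++(y-0.58)_++(y-0.76)_+$. For $m\ge2$ and $Y\le0.9$,
\[
(m-2)(Y-0.48)_+\le\Psi(Y)+0.1(m-4)_++0.28(m-5)_++0.42(m-6)_+.
\]
To see this, keep the first two copies of $(Y-0.48)_+$. Bound the third by $(Y-0.58)_++0.1$, the fourth by $(Y-0.76)_++0.28$, and any others by $0.42$. Moreover, $52\Psi(y)\ge64$ for $y\ge0.9$, and $z_j$ is not among the points counted by $d_j$. Hence
\[
\frac WN\le\frac{52}7\Big(\frac1N\sum_z\Psi(y)+0.1\tau_4+0.28\tau_5+0.42\tau_6\Big)+O(\varepsilon).
\]
By \eqref{d1}, the first term in the bracket is at most $\frac1{12}(2\cdot0.0319+0.0156+0.0043)<0.007$ for large $T$. The other three add up to less than $0.002$. Thus $W\le(0.0669+O(\varepsilon))N$.

\smallskip\noindent{\it Step 4: Conclusion.}
Since $\frac{10}7+0.0412+0.0669<1.5367$, the proposition follows from \eqref{key} when $\varepsilon$ is small. \qed

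\section{Proof of the lower bounds}

\subsection{The lower bound in Theorem \ref{main}}
Put $f(0)=f(1)=0$, $f(2)=2$, and $f(r)=4r-\frac{25}4$ for $r\ge3$.

\begin{lemma}\label{local}
Suppose that a cluster $\CC$ consists of $r$ real points and $p$ conjugate pairs of non-real points. Put $m=r+2p$ and $Q=f(r)+\frac74p$. Then, for every $\ell>0$,
\[
I:=\sum_{z,z'\in\CC}\sinc(2\pi\ell(x-x'))\ge m+c_0Q.
\]
\end{lemma}

\begin{proof}
At least $r+4p$ ordered pairs have $x=x'$. Since the Fej\'er kernel is non-negative,
\[
I\ge\frac12\int_{-1}^1(1-|u|)\Big|\sum_{z\in\CC}e(\ell ux)\Big|^2\d u\ge\frac{r+4p}2=m-\frac r2.
\]
This suffices whenever $Q\ge2.31r$. That covers the cases $r=0$; $r\ge4$; $r=3$ with $p\ge1$; and $r\in\{1,2\}$ with $p\ge2$.

If $r\in\{1,2\}$ and $p\le1$, use $I\ge r+4p+c_0(m^2-r-4p)$. For $p=0$ this is the claim. For $p=1$ it gives $I\ge m+2+10c_0>m+c_0$, which is enough.

There remains $r=3$, $p=0$. Here $I=3+2(\sinc u+\sinc v+\sinc(u+v))$ with $u,v\ge0$. If $\min\{u,v\}\le\pi$, one of the three terms is non-negative. Otherwise $u+v>2\pi$ and $\sinc(u+v)\ge-1/(3\pi)>c_0/2$. In both cases $I\ge3+5c_0$, while $Q=23/4$.
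\end{proof}

Choose $\eta$ with $C(\eta)\le\CMT+\varepsilon$, and take the clusters given by Lemma \ref{reduce}. We apply Lemma \ref{hilbert} with $c=5/2$ and the following parts.

Each non-real conjugate pair $\{z,\bar z\}$ is a part, with level $5/2$ and the line spanned by $A_z$. It contributes $\frac{15}4=2+\frac74$. If a cluster has $r\ge1$ real points, these form one part, with level $\min\{r,5/2\}$ and the line spanned by one of their vectors. All distances are then at most $\pi\delta$, so this part contributes $r+f(r)+O(\delta r)$. Subtracting $N$, we obtain
\[
\sum_jQ_j\le\big(\CMT-1+\varepsilon+O(\delta)+o(1)\big)N.
\]
Since $|P_j|^2$ is even, its average over $[0,\ell]$ is the sum $I$ of Lemma \ref{local}. Hence
\[
\frac1\ell\int_b^{b+\ell}|P_j|^2\ge\frac1\ell\int_0^\ell|P_j|^2-\frac b\ell\,m_j^2\ge m_j+c_0Q_j-\frac b\ell\,m_j^2.
\]
Sum over $j$ and use Lemma \ref{reduce} and \eqref{m4}. This gives
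\[
\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha\ge1+c_0(\CMT-1)-O\Big(\varepsilon+\ell^{-1/2}+\frac b\ell\Big)
\]
for large $T$, and completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{most}}
Let $g(x)=\sinc^2(\pi x)$, so that $\widehat g(\alpha)=(1-|\alpha|)_+$. By \eqref{fujii}, uniformly for real $u$ and $T\ge15$,
\[
\int_{u-1/2}^{u+1/2}F(\alpha,T)\d\alpha\le2\int_\R\widehat g(\alpha-u)F(\alpha,T)\d\alpha\le\frac2N\sum_{z,z'}g(x-x')\ll1.
\]
As in \cite{CMR}, we integrate $F$ against $\widehat g*\chi_{[-\ell,\ell]}$. This function differs from $\chi_{[-\ell,\ell]}$ by at most $1$, and only within distance $1$ of $\pm\ell$. Since $F$ is even, we obtain
\[
\frac1\ell\int_b^{b+\ell}F(\alpha,T)\d\alpha=\frac1N\sum_{z,z'}\sinc(2\pi\ell(x-x'))\,g(x-x')\,w(\gamma-\gamma')+O\Big(\frac b\ell\Big).
\]
The terms with $x=x'$ give $H(T)$. For $d\ne0$,
\[
\int_0^\infty\big(-\sinc(2\pi\ell d)\big)_+\frac{\d\ell}\ell\le\int_\pi^\infty\frac{\d u}{u^2}=\frac1\pi.
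\]
So the integral in the theorem is at most $\frac1{\pi N}\sum_{z,z'}g(x-x')+O(1)$, which is bounded. \qed

\section{Numerical estimates}\label{numerics}

It remains to verify \eqref{taus}. For $n=4,5,6$, evaluating the integrals $\kappa(s)$ and $V(s)$ gives the bounds below. The last column bounds the main term of \eqref{tailbound} and is computed from the rounded entries.
\[
\begin{array}{c|c|c|c|c}
n&s&\kappa(s)\ge&V(s)\le&\tau_n\\ \hline
4&2.5&0.346&0.0200&0.0090\\
5&3.6&0.289&0.0132&0.0024\\
6&4.5&0.248&0.0098&0.0010
\end{array}
\]
For larger $n$, note that $(1-v)_+\sinc(\pi v/2)\ge1-1.11v$ for $v\ge0$. We also have $\int_0^\infty\sech u\d u=\pi/2$, $\int_0^\infty u\sech u\d u<1.832$ and $\int_0^\infty u\sech^2u\d u=\log2$. Therefore
\[
\kappa(s)\ge\frac\pi{2s}-\frac{2.04}{s^2},\qquad V(s)\le\frac{\log2}{2s^2}.
\]
For $n\ge7$ take $s=3n/4$. Then $n\kappa(s)\ge1.576$ and $V(s)\le0.617/n^2$, so the main term of \eqref{tailbound} is at most
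\[
\frac{0.267}{n^3}+\frac{e^{-27n/28}}{11.8}\le\frac{0.31}{n^3}=:\tau_n.
\]
Finally, $\sum_{n\ge7}\tau_n\le0.31/(2\cdot6.5^2)<0.0037$.

\end{document}
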